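\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathbf X}
\newcommand{\hG}{\widehat G}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Sine}{\mathrm{Sine}}
\newcommand{\HS}{\mathrm{HS}}

\title{Bulk universality for sums and polynomials of random matrices\\ in the large deviation regime}
\author{Claude}
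\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose $X_1,\dots,X_d$ are $n\times n$ Hermitian matrices of bounded norm, rotated by independent Haar unitaries. Reweight their joint law by $e^{-n^2V}$, where $V$ is any $C^1$ function of finitely many normalized traces, and assume that the limiting spectra of the $X_j$ have no atoms. Let $P$ be a self-adjoint noncommutative polynomial that involves at least two variables and is not of the form $p(Q)$ with $\deg p\ge2$. We prove that, around an energy drawn from any probability density, the eigenvalues of $P(X_1,\dots,X_d)$ converge to the sine process.

No smallness or convexity is required of $V$. The theorem covers polynomials of every degree in independent GUE matrices, and Hermitian multi-matrix models at every coupling. It also covers the sum of two matrices with prescribed spectra, when its spectrum is driven close to any shape that has finite rate in the large deviation principle of Narayanan and Sheffield.
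\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation from the Horn problem and from matrix models}

Take two Hermitian matrices with prescribed spectra and independent, uniformly random eigenvectors. By the work of Knutson and Tao \cite{KT}, the density of the spectrum of their sum is the volume of a polytope of hives, times explicit Vandermonde factors. Narayanan and Sheffield \cite{NS} used this to prove a large deviation principle at speed $n^2$ for that spectrum, after bounds of Belinschi, Guionnet and Huang \cite{BGH}. Random hives and their surface tension have since been studied in \cite{NST,GN,SC}.

These results concern the macroscopic shape of the spectrum. They do not say how neighboring eigenvalues are arranged once an atypical shape has been imposed. Hives are also tied to sums, and no comparable formula is known for a general polynomial in the two matrices. In this paper we determine the microscopic arrangement, for sums and for general polynomials, under an arbitrary smooth tilt of speed $n^2$.

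Fix $d\ge2$ and $R>0$. Let $\A=\C\langle x_1,\dots,x_d\rangle$, with the involution that fixes each $x_j$, and write $\tr=n^{-1}\Tr$. Let $m_n$ be a probability measure on tuples $\X=(X_1,\dots,X_d)$ of $n\times n$ Hermitian matrices of norm at most $R$. We assume that $m_n$ is unchanged when any one $X_j$ is conjugated by a unitary. Given self-adjoint $W_1,\dots,W_k\in\A$ and a $C^1$ function $v:\R^k\to\R$, set
\begin{equation}\label{eq:model}
V(\X)=v\big(\tr W_1(\X),\dots,\tr W_k(\X)\big),\qquad \PP_n(d\X)\propto e^{-n^2V(\X)}\,m_n(d\X).
\end{equation}
Our only further assumption is the following.
\begin{itemize}
\item[(A)] Under $\PP_n$, every subsequential limit in law of the empirical spectral measure of each $X_j$ is almost surely without atoms.
\end{itemize}
There are two main examples.
\begin{enumerate}
\item The spectra of the $X_j$ are prescribed and have atomless limits. With $d=2$ and $V=0$ this includes the setting of \cite{NS}, after dividing the matrices there by $n$.
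\item The measure $m_n$ is normalized Lebesgue measure. Then $\PP_n$ is the general Hermitian multi-matrix model with a norm cutoff. Here (A) is automatic. Indeed, $\PP_n$ is at most $e^{Cn^2}$ times the law of independent scaled GUE matrices, and the rate function for the GUE spectral measure is infinite on measures with an atom \cite[Theorem 2.6.1]{AGZ}. A model without a cutoff, such as a tuple of independent GUE matrices, reduces to this one whenever its norms are bounded with probability tending to $1$.
\end{enumerate}

\begin{defn}
A nonconstant $P\in\A$ is \emph{indecomposable} if it cannot be written as $p(Q)$, with $Q\in\A$ and $p$ a polynomial in one variable of degree at least $2$.
\end{defn}

Throughout, $P$ is self-adjoint and indecomposable, and involves at least two of the variables. Let $\theta_1\le\dots\le\theta_n$ be the eigenvalues of $Z_n=P(\X)$, and put
$$\nu_n=\frac1n\sum_i\delta_{\theta_i},\qquad \Xi_n(E)=\sum_i\delta_{n(\theta_i-E)}\quad(E\in\R).$$
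Point configurations carry the vague topology. We write $\Sine_\rho$ for the determinantal point process with kernel $\sin(\pi\rho(x-y))/(\pi(x-y))$. It is empty if $\rho=0$. Our main result is Theorem~\ref{thm:main}, which reads as follows.

\medskip\noindent{\bf Theorem}: Suppose $\nu_n$ converges in law to a possibly random measure $\nu$, as it always does along a subsequence. Let $\rho$ be the density of the absolutely continuous part of $\nu$. Let $E$ be independent of the matrices and have a density. Then $(\nu_n,E,\Xi_n(E))$ converges in law to $(\nu,E,\Xi)$, where, given $(\nu,E)$, the process $\Xi$ is $\Sine_{\rho(E)}$.
\medskip

The conditions on $P$ cannot be dropped. If $P=x_1$, the spectrum may be prescribed. If $P=Q^2$, two distant parts of the spectrum of $Q$ are superposed. On the other hand, by Bergman's centralizer theorem \cite{Be}, every nonconstant self-adjoint polynomial is $p(Q)$ with $Q$ self-adjoint and indecomposable. So the theorem describes every polynomial that involves two or more variables, up to the explicit map $p$.

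Local statistics have been determined before in special cases. Che and Landon \cite{CL} treated the sum with $V=0$, under regularity assumptions on the spectra. Figalli and Guionnet \cite{FG} treated weakly coupled models, and polynomials that are small perturbations of one matrix. Some two-matrix models are exactly solvable \cite{DKM}. For general polynomials in Wigner matrices, Erd\H{o}s, Kr\"uger and Nemish \cite{EKN} proved local laws under conditions on a linearization. We know of no earlier universality theorem for a general polynomial, even in GUE matrices, or for a general strongly coupled model. Our theorem averages over the energy and gives no rate, so it does not contain the finer statements available in the special cases.

When $\nu$ is deterministic and absolutely continuous, Theorem~\ref{thm:gaps} shows that the gaps of a single sample follow the Gaudin--Mehta law. Lemma~\ref{lem:ac} proves absolute continuity for sums, and for all $P$ in the second example if the cutoff is not reached. For the randomized Horn problem we obtain Corollary~\ref{cor:horn}:

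\medskip\noindent{\bf Corollary}: In the setting of \cite{NS}, take any shape of finite rate for the spectrum of the sum, and any neighborhood of it. There is a tilt \eqref{eq:model}, depending only on that spectrum, under which the shape lies in the neighborhood with probability tending to $1$. Under this tilt, and under every other one, all limiting spectral measures are absolutely continuous and the local statistics are those of the sine process.
\medskip

The proof uses neither a local law nor Dyson Brownian motion. It has three steps.
\begin{enumerate}
\item In the large $n$ limit, and on the absolutely continuous spectrum, only functions of $P$ commute with $P$ (Section~\ref{sec:comm}). Any other commuting element would force an identity between boundary values of resolvents. We continue that identity analytically to infinity, where it yields a factorization of $z-P$.
\item It follows that, between eigenvectors with nearby eigenvalues, every polynomial acts as a scalar (Section~\ref{sec:micro}). This is the quantum ergodicity argument of Shnirelman \cite{Sh}. On the scale $1/n$, integration by parts then reduces to the loop equation of a single GUE matrix (Section~\ref{sec:loop}).
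\item That loop equation has only one stationary solution (Section~\ref{sec:unique}).
\end{enumerate}
The idea that microscopic loop equations determine the sine process, through linear differential equations for ratios of characteristic polynomials, is one we recall from a preprint of Bourgade and Huang \cite{BH}. We give a self-contained proof of the version we need, which assumes no moment bounds. The explicit ratio formulas that appear in it are classical \cite{SF}. Our encoding of local limits by random Herglotz functions follows Aizenman and Warzel \cite{AW}. Our use of derivations to exclude algebraic relations is in the spirit of \cite{CS,MSW}.

\section{Preliminaries}\label{sec:prelim}

Constants $C$ do not depend on $n$. Let $N=\deg P$, and let $\A_N$ be the space of polynomials of degree at most $N$.

\subsection{Integration by parts}

For a word $a$, define
$$\partial_ja=\sum_{a=ux_ju'}u\otimes u',\qquad \delta_ja=\sum_{a=ux_ju'}\big(u\otimes x_ju'-ux_j\otimes u'\big),$$
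and extend linearly. When $j$ is understood we write $\delta_ja=\sum a'\otimes a''$. We extend $\delta_j$ by the Leibniz rule to products of polynomials and resolvents $G(z)=(z-P)^{-1}$, $z\notin\R$, by setting
$$\delta_jG(z)=\sum G(z)P'\otimes P''G(z).$$
We use the same symbol for such an expression and for its value at $\X$.

For Hermitian $H$, let $D_H$ be $-i$ times the derivative at $t=0$ along $X_j\mapsto e^{itH}X_je^{-itH}$. Extend $D_H$ complex linearly in $H$. Then $D_Ha=\sum a'Ha''$, and
$$D_HV=\tr(H\xi_j),\qquad\text{where}\quad \xi_j=\sum_{i=1}^k v_i\sum W_i''W_i'.$$
Here $v_i$ is the $i$th partial derivative of $v$ at $(\tr W_1,\dots,\tr W_k)$. Thus $\xi_j$ is a polynomial of bounded degree, with coefficients that are continuous functions of finitely many traces.

\begin{lemma}\label{lem:ibp}
Let $a$ be a product of polynomials and resolvents, and let $\Phi$ be a $C^1$ function of $\X$. Write $D_a\Phi$ for $D_H\Phi$ evaluated at $H=a$. Then
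\begin{equation}\label{eq:ibp}
\E\Big[\Phi\Big(\sum\tr a'\,\tr a''-\tr(a\xi_j)\Big)+n^{-2}D_a\Phi\Big]=0 .
\end{equation}
\end{lemma}
\begin{proof}
The invariance of $m_n$ gives $\E[D_H\Theta-n^2\Theta D_HV]=0$ for every $C^1$ function $\Theta$. Take $H$ to be the matrix unit $e_{kl}$ and $\Theta=\Phi a_{kl}$. Sum over $k,l$ and divide by $n^2$.
\end{proof}

\subsection{The limiting algebra}

Let $\tau_n(a)=\tr a(\X)$ for $a\in\A$. This is a random point of the compact metrizable space of tracial states $\tau$ on $\A$ that satisfy $|\tau(a)|\le R^{\deg a}$ for all words $a$.

\begin{defn}
Such a state $\tau$ is \emph{admissible} if the distribution of each $x_j$ has no atoms and
\begin{equation}\label{eq:sd}
\sum\tau(a')\tau(a'')=\tau(a\xi_j)\qquad(a\in\A,\ 1\le j\le d),
\end{equation}
where the coefficients of $\xi_j$ are evaluated at $\tau$.
\end{defn}

\begin{lemma}\label{lem:adm}
Every subsequential limit in law of $\tau_n$ is almost surely admissible.
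\end{lemma}
\begin{proof}
In \eqref{eq:ibp}, take $a\in\A$ and let $\Phi$ be a polynomial in finitely many moments of $\tau_n$. Then $D_a\Phi$ is bounded. In the limit, the difference of the two sides of \eqref{eq:sd} is therefore orthogonal to every such $\Phi(\tau)$. It vanishes almost surely by the Stone--Weierstrass theorem. The absence of atoms is (A).
\end{proof}

For admissible $\tau$, let $M$ be the von Neumann algebra generated by the $x_j$ in the GNS representation. The trace $\tau$ is faithful on $M$, and polynomials are dense in $L^2(M)$, whose norm is $\|m\|_2=\tau(m^*m)^{1/2}$. Equation \eqref{eq:sd} extends to products of polynomials and resolvents. For large spectral parameters this follows by expanding in Neumann series, and in general by analytic continuation.

The operator $u\otimes u'\mapsto u\otimes x_ju'-ux_j\otimes u'$ on $L^2(M)\otimes L^2(M)$ sends $\partial_ja$ to $\delta_ja$. It is injective, because the square of an atomless measure gives no mass to the diagonal.

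\begin{lemma}\label{lem:inj}
If $\tau$ is admissible, the map $\A\to M$ is injective.
\end{lemma}
\begin{proof}
Let $p\ne0$ have least degree in the kernel. Equation \eqref{eq:sd} for $a=bpc$ gives $\sum\tau(bp')\tau(p''c)=0$ for all $b,c\in\A$. So $\delta_jp$, and hence $\partial_jp$, vanishes in $L^2(M)\otimes L^2(M)$. Both legs of $\partial_jp$ have degree less than $\deg p$, so $\partial_jp=0$ in $\A\otimes\A$. As this holds for every $j$, $p$ is a nonzero constant, which is impossible.
\end{proof}

\section{Cauchy transforms and factorization}\label{sec:tools}

For a complex Borel measure $\sigma$ on $\R$, let $\mathcal K\sigma(z)=\int(z-x)^{-1}d\sigma(x)$, and let $\|\sigma\|$ be its total variation. We write $|S|$ for Lebesgue measure. The following facts are classical; see \cite{CMR}, and \cite{Po} for the last one.

\begin{theorem}\label{thm:cauchy}
\begin{enumerate}
\item[(i)] {\rm(Fatou, Plemelj, Privalov)} The nontangential limits $\mathcal K\sigma(E\pm i0)$ exist and are finite for almost every $E$. Moreover $\mathcal K\sigma(E-i0)-\mathcal K\sigma(E+i0)$ is $2\pi i$ times the density of the absolutely continuous part of $\sigma$.
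\item[(ii)] {\rm(Kolmogorov)} $|\{E:|\mathcal K\sigma(E+i\eta)|>t\}|\le C\|\sigma\|/t$ for every $\eta\neq0$, and also for $\eta=\pm0$. Here $C$ is an absolute constant.
\item[(iii)] {\rm(Luzin, Privalov)} A holomorphic function on the upper half-plane with nontangential limit $0$ on a set of positive measure is identically $0$.
\item[(iv)] {\rm(Poltoratski)} If $\sigma\ge0$ and $h\in L^1(\sigma)$, then $|\mathcal K\sigma(E+i\eta)|\to\infty$ and $\mathcal K(h\sigma)(E+i\eta)/\mathcal K\sigma(E+i\eta)\to h(E)$ as $\eta\downarrow0$, for almost every $E$ with respect to the singular part of $\sigma$.
\end{enumerate}
\end{theorem}

We also use two results about free algebras.

\begin{theorem}[Amitsur \cite{Am}, Cohn \cite{Co}]\label{thm:cohn}
Let $\K$ be an algebraically closed field of characteristic $0$. Suppose a $k\times k$ matrix over $\K\langle x_1,\dots,x_d\rangle$ becomes singular whenever the $x_j$ are replaced by square matrices over $\K$ of a common size. Then it is the product of a $k\times(k-1)$ matrix and a $(k-1)\times k$ matrix over $\K\langle x_1,\dots,x_d\rangle$.
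\end{theorem}

\begin{theorem}[Vol\v{c}i\v{c} \cite{Vo}]\label{thm:bertini}
Let $Q\in\A$ be nonconstant. If $Q-z$ is a product of two nonconstant polynomials for infinitely many $z\in\C$, then $Q$ is not indecomposable.
\end{theorem}

Fix a linear complement $\W$ of $\C P$ in $\A_N$ that contains $1$. It is then a complement of $\C(P-z)$ for every scalar $z$. From now on $\K=\bigcup_k\C((z^{-1/k}))$ is the algebraically closed field of Puiseux series in $1/z$. Let $\mathsf G=\sum_{k\ge0}P^kz^{-k-1}$ be the formal resolvent. The next lemma is the only place where indecomposability is used.

\begin{lemma}\label{lem:alg}
There are no nonzero $q,r\in\W\otimes\K$ such that every coefficient of the series $q\,\mathsf G\,r$ lies in $\A_N$.
\end{lemma}
\begin{proof}
Suppose there are, and let $t=q\,\mathsf G\,r\in\A_N\otimes\K$. When complex matrices are substituted for the $x_j$, the series $\mathsf G$ becomes the inverse of $z-P$ over $\K$. By the Schur complement formula,
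$$L=\begin{pmatrix}z-P&r\\ q&t\end{pmatrix}$$
becomes singular. Its determinant is a polynomial in the entries of the substituted matrices, so it also vanishes for matrices over $\K$. By Theorem~\ref{thm:cohn}, $L$ is a column times a row. Thus
$$z-P=\alpha\beta,\qquad r=\alpha\beta_1,\qquad q=\alpha_1\beta$$
in $\K\langle x_1,\dots,x_d\rangle$. If $\beta$ were constant, comparing degrees would show that $r$ is a scalar multiple of $z-P$. This is impossible for $0\ne r\in\W\otimes\K$. In the same way, using $q$, we see that $\alpha$ is not constant.

Let $a=\deg\alpha$. Multiplication defines a morphism $\mathbf P(\A_a)\times\mathbf P(\A_{N-a})\to\mathbf P(\A_N)$. By elimination theory its image is cut out by polynomial equations with complex coefficients, and the same equations are valid over $\K$. They hold at $z-P$ with $z$ transcendental over $\C$. Hence they hold at $z-P$ for every $z\in\C$, contradicting Theorem~\ref{thm:bertini}.
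\end{proof}

\section{The commutant of a polynomial}\label{sec:comm}

Fix an admissible $\tau$. This section leads up to Theorem~\ref{thm:masa}, which identifies the elements of $M$ that commute with $Z=P(x_1,\dots,x_d)$.

Let $\nu$ be the distribution of $Z$, and let $S_0$ be a Lebesgue null Borel set that carries its singular part. For $m\in M$ put $\nu_m(S)=\tau(m1_S(Z))$. Then $|\nu_m|\le\|m\|\nu$ and $\|\nu_m\|\le\|m\|_2$. Let $\rho_m$ be the density of the absolutely continuous part of $\nu_m$, and let $\rho=\rho_1$. The map $m\mapsto\rho_m$ is a contraction from $L^2(M)$ to $L^1(\R)$. For $a\in\A$ put
$$g_z(a)=\tau(aG(z))=\mathcal K\nu_a(z),\qquad g^\pm(a)=g_{E\pm i0}(a).$$
Let $\mathcal C$ be the commutant of $Z$ in $M$, and let $\Pi:M\to\mathcal C$ be the trace preserving conditional expectation. On $L^2(M)$ it is the orthogonal projection onto the kernel of $m\mapsto[Z,m]$.

\begin{defn}
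For $y\in\mathcal C$ and $a\in\A$, let $\psi_y(a)=\rho_{ay}(E)$.
\end{defn}

Since $\A$ has a countable basis, $g^\pm$ and $\psi_y$ are linear functionals on $\A$ for almost every $E$. We suppress $E$ from the notation, and null sets may depend on $y$. We have $g^--g^+=2\pi i\psi_1$ and $\psi_y(a(P-E))=0$. If $y\ge0$, then $\psi_y$ is a positive functional for almost every $E$. In that case
$$I_y=\{q\in\A:\psi_y(q^*q)=0\}=\{q\in\A:\psi_y(cq)=0\text{ for all }c\in\A\}$$
is a left ideal that contains $P-E$.

\begin{lemma}\label{lem:lin}
Let $y\in\mathcal C$. For almost every $E$, all $j$, all $b,c\in\A$ and both choices of sign,
\begin{multline}\label{eq:lin}
\sum g^\pm(P'b)\,\psi_y(cP'')+\sum\psi_y(P'b)\,g^\mp(cP'')\\
+\sum\tau(b')\,\psi_y(cb'')+\sum\psi_y(c'b)\,\tau(c'')=\psi_y(c\xi_jb).
\end{multline}
\end{lemma}
\begin{proof}
The identity is linear in $\psi_y$. It passes to $L^2$ limits in $y$, along subsequences on which the densities converge almost everywhere. So we may assume that $y=\Pi a$ with $a\in\A$. Let $z=E\pm i\eta$ and
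$$T=\frac\eta\pi\,G(z)\,a\,G(\bar z).$$
We claim that $\tau(mT)\to\psi_y(m)$ in measure as $\eta\downarrow0$, for each $m\in\A$.

Left and right multiplication by $Z$ commute on $L^2(M)$. Hence $\Gamma(S\times S')=\tau(m1_S(Z)a1_{S'}(Z))$ defines a finite complex measure on $\R^2$, and
$$\tau(mT)=\int\frac{\eta/\pi}{(z-x)(\bar z-x')}\,d\Gamma(x,x').$$
The restriction of $\Gamma$ to the diagonal is $\nu_{my}$. It contributes the Poisson integral of $\nu_{my}$, which tends to $\psi_y(m)$ almost everywhere. As a function of $E$, the integrand has $L^1$ norm at most $1$, and this norm tends to $0$ when $x\ne x'$. By dominated convergence, the off-diagonal part tends to $0$ in $L^1(\R)$. This proves the claim.

Now apply \eqref{eq:sd} to $bTc$. The Leibniz rule gives
\begin{multline*}
\sum g_z(P'b)\tau(cP''T)+\sum\tau(P'bT)g_{\bar z}(cP'')+\frac\eta\pi\sum g_z(a'b)g_{\bar z}(ca'')\\
+\sum\tau(b')\tau(cb''T)+\sum\tau(c'bT)\tau(c'')=\tau(c\xi_jbT).
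\end{multline*}
As $\eta\downarrow0$ the third sum tends to $0$ almost everywhere, and we obtain \eqref{eq:lin}.
\end{proof}

\begin{lemma}\label{lem:r}
Let $0\le y\in\mathcal C$. For almost every $E$ with $\psi_y(1)>0$, there are $j$ and $c\in\A$ such that
\begin{equation}\label{eq:r}
r=\sum\psi_y(cP'')\,P'\in\A_N
\end{equation}
is not a scalar multiple of $P-E$.
\end{lemma}
\begin{proof}
For a word $u$, let $uP_u$ be the sum of the terms of $P$ that begin with $u$. Then
$$\delta_jP=\sum_{\text{words }u}\big(u\otimes x_jP_{ux_j}-ux_j\otimes P_{ux_j}\big).$$
Call $j$ \emph{active} if $P_{ux_j}\notin I_y$ for some $u$. In that case take such a word $u$ of maximal length, and take $c$ with $\psi_y(cP_{ux_j})\ne0$. The polynomial \eqref{eq:r} then has degree $\deg u+1$, and all its words of top degree end in $x_j$. Two active indices therefore give two linearly independent polynomials $r$. So it suffices to show that for every $k$, some $j\ne k$ is active.

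Among the prefixes of words of $P$ that end in a letter other than $x_k$, choose a longest one, $ux_j$. It exists because $P$ involves at least two variables. Then $p=P_{ux_j}$ is a nonzero polynomial in $x_k$ alone. Since $x_k$ has no atoms, $p$ is an injective operator. Let $S$ be the set of $E\notin S_0$ at which $\psi_y(p^*p)=0<\psi_y(1)$. Then $\tau(p^*p\,y1_S(Z))=0$, so $py^{1/2}1_S(Z)=0$, and so $y1_S(Z)=0$. Thus $\int_S\rho_y=0$, which forces $|S|=0$. Hence $j$ is active for almost every $E$ with $\psi_y(1)>0$.
\end{proof}

Informally, the next lemma says that a generalized eigenvector of $Z$ satisfies no equation of degree at most $N$ other than the eigenvalue equation.

\begin{lemma}\label{lem:null}
Let $0\le y\in\mathcal C$. For almost every $E$ with $\psi_y(1)>0$, we have $I_y\cap\A_N=\C(P-E)$.
\end{lemma}
\begin{proof}
Let $\mathcal U=\{u\in\A:\tau(ut)=0\text{ for all }t\in\A_N\}$, and let $u_1,u_2,\dots$ be a basis of $\mathcal U$. Suppose the lemma fails on a set of energies that is not null. At almost every such $E$ there is a nonzero $q\in I_y\cap\W$, and there are $j,c,r$ as in Lemma~\ref{lem:r}.

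Take $b=uq$ in \eqref{eq:lin}, with the upper signs. Every term in which the argument of $\psi_y$ ends in $q$ vanishes. What remains is
$$g^+(ruq)+\sum\tau(uq')\,\psi_y(cq'')=0 .$$
Each $q'$ lies in $\A_N$, so $g^+(ruq)=0$ for all $u\in\mathcal U$. For such $u$ we also have $g^+((E-P)uq)=\tau(uq)=0$. We may therefore subtract a multiple of $P-E$ from $r$ and assume that $0\ne r\in\W$.

Consider the bilinear forms $B_i^z(r,q)=g_z(ru_iq)$ on $\W\times\W$. We have shown that at $z=E+i0$ they have a common zero in $\mathbf P(\W)\times\mathbf P(\W)$. Fix $k$. By elimination theory, $k$ bilinear forms have a common zero if and only if finitely many polynomials in their coefficients vanish, and the same polynomials serve over $\K$. Evaluate one of these polynomials at $(B_1^z,\dots,B_k^z)$. The result is a holomorphic function of $z$ with nontangential limit $0$ on a set of positive measure. By Theorem~\ref{thm:cauchy}(iii) it vanishes identically, and so does its Laurent series at infinity.

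The Laurent series of $B_i^z(r,q)$ is $\tau(u_i\,q\,\mathsf G\,r)$, with $\tau$ applied coefficientwise. So for every $k$, the first $k$ of these forms have a common zero over $\K$. A decreasing chain of Zariski closed sets stabilizes. Hence there are nonzero $q,r\in\W\otimes\K$ with $\tau(u\,q\,\mathsf G\,r)=0$ for all $u\in\mathcal U$.

By Lemma~\ref{lem:inj}, $\tau(a^*b)$ is an inner product on $\A$, and $\mathcal U=\mathcal U^*$ is the orthogonal complement of the finite dimensional space $\A_N$. Every coefficient of $q\,\mathsf G\,r$ thus lies in $\A_N$. This contradicts Lemma~\ref{lem:alg}.
\end{proof}

\begin{defn}\label{def:bulk}
The \emph{bulk} is $B=\{E\notin S_0:\rho(E)>0\}$. For $a\in\A$ and almost every $E\in B$, let
$$\omega_a=\rho_a(E)/\rho(E),\qquad h_a=g^\pm(a)-\omega_a\,g^\pm(1).$$
\end{defn}
The two signs give the same $h_a$, and $|\omega_a|\le\|a\|$.

\begin{theorem}\label{thm:masa}
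\begin{enumerate}
\item[(i)] For every $a\in\A$, we have $(\Pi a)1_B(Z)=\omega_a(Z)1_B(Z)$.
\item[(ii)] For almost every $E\in B$, there are $j$ and words $b,c$ such that
$$A_{j,b,c}:=\sum\omega_{P'b}\,\omega_{cP''}\ne0.$$
\end{enumerate}
\end{theorem}
\begin{proof}
We start with a consequence of the last two lemmas. Let $y_1,y_2\in\mathcal C$ be nonnegative. For almost every $E$ at which $\psi_{y_1}(1)$ and $\psi_{y_2}(1)$ are both positive,
\begin{equation}\label{eq:nonzero}
\sum\psi_{y_1}(P'b)\,\psi_{y_2}(cP'')\ne0\quad\text{for some }j,b,c.
\end{equation}
Indeed, take $j,c,r$ from Lemma~\ref{lem:r} for $y_2$, and take $b=r^*$. The sum is then $\psi_{y_1}(rr^*)$, which is positive by Lemma~\ref{lem:null}. By linearity, $b$ and $c$ can be replaced by words. The case $y_1=y_2=1$ is (ii).

Now let $y\in\mathcal C$ be a projection. Subtract the two versions of \eqref{eq:lin}, and use $g^--g^+=2\pi i(\psi_y+\psi_{1-y})$. This gives, almost everywhere,
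$$\sum\rho_{P'b(1-y)}\,\rho_{cP''y}=\sum\rho_{P'by}\,\rho_{cP''(1-y)} .$$
Replace $b$ by a sequence of polynomials that converges to $by$ in $L^2(M)$. In the limit the left side is $0$, while the right side keeps its value. So $\sum\psi_y(P'b)\psi_{1-y}(cP'')=0$ almost everywhere, for all $j,b,c$. By \eqref{eq:nonzero}, $\rho_y\rho_{1-y}=0$ almost everywhere.

Let $S=\{E\in B:\rho_{1-y}(E)=0\}$. Then $\tau((1-y)1_S(Z))=0=\tau(y1_{B\setminus S}(Z))$, so $y1_B(Z)=1_S(Z)$. Projections generate $\mathcal C$, so every element of $\mathcal C1_B(Z)$ is a function of $Z$. For $(\Pi a)1_B(Z)$ that function is $\omega_a1_B$, because $\nu_{\Pi a}=\nu_a$.
\end{proof}

\section{Resolvents on the microscopic scale}\label{sec:micro}

In this section the matrices are deterministic, and $\tau_n$ converges to an admissible $\tau$. We show that for most energies in the bulk, all resolvent traces at distance $1/n$ from the real axis can be expressed through a single one. For $E\in\R$, $w\in\C\setminus\R$ and $a\in\A$, put
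$$\hG(w)=\big(w-n(Z_n-E)\big)^{-1},\qquad s_n^a(w)=\Tr\big(a\hG(w)\big)=\tr\big(aG(E+w/n)\big),\qquad s_n=s_n^1 .$$
The poles of $s_n$ are the points of $\Xi_n(E)$. We have
\begin{equation}\label{eq:tight}
|\{E:|s_n(w)|>t\}|\le C/t,\qquad \|\hG(w)\|_\HS^2=|\im s_n(w)|/|\im w|,
\end{equation}
where the first bound is Theorem~\ref{thm:cauchy}(ii) and $\|\cdot\|_\HS$ is the unnormalized Hilbert--Schmidt norm.

\begin{lemma}\label{lem:micro}
Fix $a\in\A$ and $v,w\in\C\setminus\R$. As functions of $E\in B$, both
$$s_n^a(w)-\omega_as_n(w)-h_a\qquad\text{and}\qquad\|\hG(v)(a-\omega_a)\hG(w)\|_\HS$$
tend to $0$ in Lebesgue measure.
\end{lemma}
\begin{proof}
Fix $0<\eps<1$, and a compact interval $J$ that contains all the spectra. We make three choices.
\begin{itemize}
\item A compact set $K\subset B$ with $|B\setminus K|<\eps$.
\item A polynomial $p$ with $|p|\le\|a\|+1$ on $J$ and $\int_B|p-\omega_a|^2(1+\rho)<\eps^2$. It exists by the theorems of Luzin and Weierstrass.
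\item A continuous $\chi:\R\to[0,1]$, equal to $1$ near $K$, with $(2\|a\|+1)^2\int_{S_0}\chi^2d\nu<\eps^2$. It exists because $K\cap S_0=\emptyset$.
\end{itemize}
Let $a^\circ=a-p(P)\in\A$. By Theorem~\ref{thm:masa}(i), $\|\chi(Z)\,\Pi a^\circ\|_2^2\le2\eps^2$.

Let $a^\circ_{ik}$ be the entries of $a^\circ(\X)$ in an eigenbasis of $Z_n$. The measure $n^{-1}\sum_{i,k}|a^\circ_{ik}|^2\delta_{(\theta_i,\theta_k)}$ has moments $\tau_n(P^la^\circ P^{l'}a^{\circ*})$. It therefore converges weakly to the joint spectral measure of left and right multiplication by $Z$ in the vector $a^\circ\in L^2(M)$. The integral of $\chi^2$ over the diagonal, for that limit, is $\|\chi(Z)\Pi a^\circ\|_2^2$. It follows that
\begin{equation}\label{eq:qe}
\limsup_{n\to\infty}\frac1n\sum_{i,k}\frac{\chi(\theta_i)^2|a^\circ_{ik}|^2}{1+n^2(\theta_i-\theta_k)^2}\le2\eps^2 .
\end{equation}
To see this, replace $n^2$ in the denominator by a fixed constant, take the limit in $n$, and then let the constant tend to infinity.

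We turn to the first quantity. Let $\nu_n^\circ=n^{-1}\sum_ia^\circ_{ii}\delta_{\theta_i}$, which converges weakly to $\nu_{a^\circ}$. By the terms $i=k$ of \eqref{eq:qe} and Cauchy--Schwarz, $\|\chi\nu_n^\circ\|\le2\eps$ for large $n$, and hence $\|\chi\nu_{a^\circ}\|\le2\eps$. With $z=E+w/n$,
$$s_n^a(w)=p(z)s_n(w)+\mathcal K(\chi\nu^\circ_n)(z)+\Big[\mathcal K\big((1-\chi)\nu_n^\circ\big)(z)-\int\frac{p(z)-p(x)}{z-x}\,d\nu_n(x)\Big].$$
The same decomposition holds for $g^+(a)$, with the limiting measures and $z=E+i0$. The bracket converges to its counterpart uniformly on $K$. So on $K$,
\begin{multline*}
s_n^a(w)-\omega_as_n(w)-h_a=(p(E)-\omega_a)\big(s_n(w)-g^+(1)\big)+(p(z)-p(E))s_n(w)\\
+\mathcal K(\chi\nu_n^\circ)(z)-\mathcal K(\chi\nu_{a^\circ})(E+i0)+o(1).
\end{multline*}
Apply Chebyshev's inequality and Theorem~\ref{thm:cauchy}(ii). Outside a set of measure $C\eps^{1/4}$, we have $|p(E)-\omega_a|\le\eps^{1/2}$ and $|s_n(w)|+|g^+(1)|\le\eps^{-1/4}$, and the two Cauchy transforms are at most $\eps^{1/2}$ in modulus. There the whole expression is at most $3\eps^{1/4}+o(1)$ in modulus. As $\eps$ is arbitrary, the first assertion follows.

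For the second quantity, we use
$$\int_K\frac{dE}{|v-n(\theta_i-E)|^2\,|w-n(\theta_k-E)|^2}\le\frac{C}{n\,(1+n^2(\theta_i-\theta_k)^2)},$$
where $C$ depends only on $v$ and $w$. If $\chi(\theta_i)<1$, then $\theta_i$ is bounded away from $K$ and the integral is $O(n^{-3})$. Since $\sum_{i,k}|a^\circ_{ik}|^2=O(n)$, \eqref{eq:qe} gives
$$\limsup_{n\to\infty}\int_K\|\hG(v)a^\circ\hG(w)\|_\HS^2\,dE\le2C\eps^2 .$$
Finally, $a-\omega_a=a^\circ+(p(Z_n)-p(E))+(p(E)-\omega_a)$. The operator norm of $(p(Z_n)-p(E))\hG(w)$ is $O(1/n)$. So the last two terms contribute at most
$$\|\hG(v)\|_\HS\big(O(1/n)+|p(E)-\omega_a|/|\im w|\big).$$
By \eqref{eq:tight} this is small outside a set of small measure, as before.
\end{proof}

\begin{lemma}\label{lem:empty}
For each $L>0$ and each bounded interval $J$, the measure of the set of $E\in J\setminus B$ for which $\Xi_n(E)$ has a point in $[-L,L]$ tends to $0$.
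\end{lemma}
\begin{proof}
Take a compact $K\subset J\setminus(B\cup S_0)$ that omits measure less than $\eps$. Since $\nu(K)=0$, it has a closed neighborhood $K'$ with $\nu(K')<\eps$. For large $n$, the energies in $K$ within $L/n$ of an eigenvalue have measure at most $2L\nu_n(K')\le2L\eps$.
\end{proof}

\section{The limiting loop equation}\label{sec:loop}

We return to random matrices. Lemma~\ref{lem:loop} will show that every local limit satisfies an equation in which $P$ and $V$ no longer appear.

Let $\mathcal H$ be the space of functions
$$s(w)=\alpha-\beta w+\sum_{x\in\Xi}\Big(\frac1{w-x}+\frac{x}{1+x^2}\Big).$$
Here $\alpha\in\R$, $\beta\ge0$, and $\Xi$ is a configuration in $\R$, possibly with multiplicities, such that $\sum_{x\in\Xi}(1+x^2)^{-1}<\infty$. Give $\mathcal H$ the topology of locally uniform convergence on $\C\setminus\R$. By the Herglotz representation and Montel's theorem, the sets $\{|s(w)|\le C\}$ are compact for each nonreal $w$, and $s\mapsto\Xi$ is continuous. Put
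$$K_s(w,v)=\frac{\partial}{\partial v}\,\frac{s(w)-s(v)}{w-v}=\sum_{x\in\Xi}\frac1{(w-x)(v-x)^2}.$$

\begin{defn}
A \emph{test function} is a compactly supported $C^1$ function $\Psi$ of $s(v_1),\dots,s(v_k)$, where $k\ge1$ and $\im v_i>0$. Since $s(\bar v)=\overline{s(v)}$, we denote its Wirtinger derivatives by $\partial\Psi/\partial s(v)$, for $v\in\{v_1,\bar v_1,\dots,v_k,\bar v_k\}$. For $\ell\in\R$, $\rho>0$ and $w\notin\R$, set
$$\mathcal L_w\Psi=\big((s(w)-\ell)^2+\pi^2\rho^2\big)\Psi+\sum_v\frac{\partial\Psi}{\partial s(v)}\,K_s(w,v).$$
A random element $s$ of $\mathcal H$ \emph{satisfies the loop equation with parameters $(\ell,\rho)$} if $\E\,\mathcal L_w\Psi=0$ for all such $w$ and $\Psi$. It is \emph{stationary} if $s(\cdot+t)$ has the law of $s$ for every $t\in\R$.
\end{defn}

Let $E$ be independent of the matrices and have a density. Start from any subsequence, and pass to a further one along which $\tau_n$ converges in law. By Skorokhod's theorem we may realize the matrices on one probability space so that $\tau_n\to\tau$ almost surely. By Lemma~\ref{lem:adm}, $\tau$ is admissible. The quantities $g^\pm(a)$, $\rho(E)$, $\omega_a$ and $h_a$ are given by vertical limits of Cauchy transforms, so they are Borel functions of $(\tau,E)$. The event $\{E\in B\}$ agrees almost surely with $\{\rho(E)>0\}$.

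By \eqref{eq:tight}, $s_n$ is tight in $\mathcal H$. After a last extraction, $(\tau,E,s_n)$ converges in law to some $(\tau,E,s)$. The law of $(\tau,E)$ does not depend on $n$. Hence, approximating $\kappa$ in $L^1$ by continuous functions,
\begin{equation}\label{eq:stable}
\E[\kappa(\tau,E)\Phi(s_n)]\to\E[\kappa(\tau,E)\Phi(s)]
\end{equation}
for every bounded Borel $\kappa$ and every bounded continuous $\Phi$.

\begin{lemma}\label{lem:loop}
For almost every $(\tau,E)$ with $E\in B$, the conditional law of $s$ is stationary and satisfies the loop equation with $\ell=\re g^+(1)$ and $\rho=\rho(E)$.
\end{lemma}
\begin{proof}
Replacing $E$ by $E+t/n$ turns $s_n$ into $s_n(\cdot+t)$, and changes the law of $E$ by $o(1)$ in total variation. So $(\tau,E,s(\cdot+t))$ has the law of $(\tau,E,s)$. This gives conditional stationarity for rational $t$, and then for all $t$ by continuity.

Fix $j$, words $b,c$, a nonreal $w$ and a test function $\Psi$. We apply Lemma~\ref{lem:ibp} to $a=b\,G(E+w/n)\,c$. The factor that multiplies $\Phi$ in \eqref{eq:ibp} is then
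$$Q_n=\sum s_n^{P'b}s_n^{cP''}+\sum\tau_n(b')s_n^{cb''}+\sum s_n^{c'b}\tau_n(c'')-s_n^{c\xi_jb},$$
with all traces evaluated at $w$. It involves $s_n^m(w)$ only for $m$ in a fixed finite set $\mathcal M$ of words.

\emph{Removing the tails.} We have no moment bounds on these traces, so we cut them off. Let $\chi$ be a smooth compactly supported function on $\C$ that equals $1$ on the unit disc. For $L>0$ put
$$\Theta_n=\prod_{m\in\mathcal M}\chi\big(s_n^m(w)/L\big),\qquad I_n=\Psi(s_n)\Theta_nQ_n+n^{-2}D_a\big(\Psi(s_n)\Theta_n\big).$$
For $m\in\A$ and $v\notin\R$,
\begin{equation}\label{eq:grad}
n^{-2}D_as_n^m(v)=\sum\Tr\big(m\hG(v)\,P'b\,\hG(w)\,cP''\,\hG(v)\big)+\frac1n\sum\Tr\big(m'b\,\hG(w)\,cm''\,\hG(v)\big).
\end{equation}
When $s_n$ is in the support of $\Psi$, it lies in a compact subset of $\mathcal H$. By \eqref{eq:tight}, the resolvents in \eqref{eq:grad} then have bounded Hilbert--Schmidt norms. Hence $|I_n|\le C$ surely.

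Let $\kappa(\tau,E)$ be a polynomial in finitely many moments of $\tau$, with coefficients that are bounded Borel functions of $E$. For each fixed $E$, use \eqref{eq:ibp} with $\Phi=\kappa(\tau_n,E)\Psi(s_n)\Theta_n$. Since $\|a\|=O(n)$, the derivative of $\kappa$ contributes $O(1/n)$. Since $\tau_n\to\tau$, we obtain
\begin{equation}\label{eq:In}
\E[\kappa(\tau,E)I_n]\to0 .
\end{equation}
Such $\kappa$ are dense in $L^1$ and the $I_n$ are uniformly bounded. So \eqref{eq:In} holds for every bounded Borel $\kappa$.

\emph{Identifying the limit.} Take $\kappa$ supported on an event on which $E\in B$ and on which $g^+(1)$ and the $h_m$, $m\in\mathcal M$, are bounded. On this event Lemma~\ref{lem:micro} gives convergence in probability. Choose $L$ large in terms of these bounds and of $\Psi$. By the first part of that lemma, outside an event of probability $o(1)$, we have $|s_n^m(w)|<L$ for all $m\in\mathcal M$ whenever $\kappa\ne0$ and $s_n$ is in the support of $\Psi$. There $\Theta_n=1$ and $D_a\Theta_n=0$.

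Write $A=A_{j,b,c}$. By the same part of Lemma~\ref{lem:micro}, $Q_n-Q(s_n(w))\to0$ in probability. Here $Q(x)$ is obtained from $Q_n$ by replacing $\tau_n$ by $\tau$ and each $s_n^m$ by $\omega_mx+h_m$. It is a polynomial of degree at most $2$, in which $x^2$ has coefficient $A$. At $x=g^\pm(1)$ we have $\omega_mx+h_m=g^\pm(m)$. So the boundary values of \eqref{eq:sd} for $bG(z)c$ say exactly that $Q(g^\pm(1))=0$. The two roots $g^\pm(1)=\ell\mp i\pi\rho$ are distinct, and therefore
$$Q(x)=A\big((x-\ell)^2+\pi^2\rho^2\big).$$
Next take $m=1$ in \eqref{eq:grad}, and apply the second part of Lemma~\ref{lem:micro} to $P'b$ and to $cP''$. As $\Tr(\hG(v)^2\hG(w))=K_{s_n}(w,v)$, we get
$$n^{-2}D_as_n(v)-A\,K_{s_n}(w,v)\to0\quad\text{in probability}.$$
The same number $A$ appears in both terms. Thus $\kappa\cdot(I_n-A\,\mathcal L_w\Psi(s_n))$ is bounded and tends to $0$ in probability. By \eqref{eq:In} and \eqref{eq:stable}, $\E[\kappa A\,\mathcal L_w\Psi(s)]=0$.

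It follows that $A_{j,b,c}\,\E[\mathcal L_w\Psi(s)\mid\tau,E]=0$ almost surely on $\{E\in B\}$. There are countably many triples $(j,b,c)$, and by Theorem~\ref{thm:masa}(ii) one of them has $A_{j,b,c}\ne0$. So the conditional expectation vanishes. Apply this to a countable dense family of pairs $(w,\Psi)$, and extend to all pairs by continuity.
\end{proof}

\section{Uniqueness for the loop equation}\label{sec:unique}

The substitution $s\mapsto\rho^{-1}(s(\cdot/\rho)-\ell)$ reduces the parameters of the loop equation to $(0,1)$. In this section $s$ is stationary and satisfies the loop equation with these parameters. Theorem~\ref{thm:unique} will show that its law is determined. We first extract moment bounds from the equation itself.

\begin{lemma}\label{lem:tails}
For every compact $K\subset\C\setminus\R$ and every $t>0$, we have $\E\exp(t\sup_K|s|)<\infty$.
\end{lemma}
\begin{proof}
Fix $w$ with $\eta=\im w>0$, and write $u=|s(w)|^2$. For $v\in\{w,\bar w\}$,
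$$|K_s(w,v)|\le\eta^{-1}\sum_{x\in\Xi}|w-x|^{-2}\le\eta^{-2}|s(w)| .$$
Let $\eps=\eta^2/4$ and $f_T(u)=e^{\eps u}/(1+e^{2\eps(u-T)})$. Then $|f_T'|\le\eps f_T$, and $f_T(u)$ increases to $e^{\eps u}$ as $T\to\infty$. The function $\Psi=\overline{s(w)}^{\,2}f_T(u)$ decays rapidly, so by truncation it may be used in the loop equation. This gives
$$\E[u^2f_T]\le\pi^2\E[uf_T]+\eta^{-2}\E[2uf_T+2\eps u^2f_T].$$
Equivalently, $\E[u(u-c)f_T]\le0$, where $c=2\pi^2+4\eta^{-2}$. Now $u(u-c)\ge2c^2$ for $u\ge2c$, and $u(u-c)\ge-c^2/4$ for $u\le c$. Hence $\E[f_T;u\ge2c]\le e^{\eps c}/8$. Letting $T\to\infty$,
$$\E\exp\big(\eta^2|s(w)|^2/4\big)\le2e^{2\eps c}=2e^{\pi^2\eta^2+2}.$$
By the mean value property, $\sup_K|s|$ is at most a constant times the average of $|s|$ over a slightly larger compact set. Jensen's inequality finishes the proof.
\end{proof}

\begin{theorem}\label{thm:unique}
At most one stationary law on $\mathcal H$ satisfies the loop equation with parameters $(0,1)$.
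\end{theorem}
\begin{proof}
The residues of $s$ are positive integers. So $s=\zeta'/\zeta$ for a real entire function $\zeta$, unique up to a constant factor. We have $|\zeta(\bar z)|=|\zeta(z)|$. Since $\im s\le0$ in the upper half-plane, $|\zeta(x+iy)|$ is nondecreasing in $|y|$.

Fix $m\ge1$, and assign to each of $w_1,\dots,w_m$ one of the two open half-planes. For $w_k$ in its half-plane and $z_k\in\C$, put
$$F=\prod_{k=1}^m\frac{\zeta(z_k)}{\zeta(w_k)},\qquad \F=\E F .$$
If $z_k$ lies in the half-plane of $w_k$, then $\zeta(z_k)/\zeta(w_k)=\exp\int_{w_k}^{z_k}s$. The two properties of $|\zeta|$ bound the general case by this one. By Lemma~\ref{lem:tails}, $\F$ is finite and holomorphic on its connected domain. It has four further properties.
\begin{itemize}
\item[(a)] It stays bounded when one $w_k$ moves vertically away from the real axis.
\item[(b)] It is invariant under a common real translation of all the variables.
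\item[(c)] It is symmetric in $z_1,\dots,z_m$.
\item[(d)] It equals $1$ when $z_k=w_k$ for all $k$.
\end{itemize}

\emph{A linear system.} List the $2m$ variables as $u_a$. Put $e_a=1$ for the $z_k$ and $e_a=-1$ for the $w_k$, and write $u_{ab}=u_a-u_b$. By Lemma~\ref{lem:tails} and truncation, the loop equation holds for exponentials of linear combinations of values of $s$. Suppose each $z_k$ lies in the half-plane of $w_k$. Passing to the limit in Riemann sums, we get
$$\E\Big[F\Big(s(w)^2+\pi^2+\sum_be_b\frac{s(w)-s(u_b)}{w-u_b}\Big)\Big]=0 .$$
Now let $w\to u_a$, and write $\F_a=\partial\F/\partial u_a$. We have $\partial F/\partial u_a=e_as(u_a)F$ and $\partial^2F/\partial u_a^2=(s(u_a)^2+e_as'(u_a))F$. Therefore
\begin{equation}\label{eq:pde}
\F_{aa}+\pi^2\F+\sum_{b\ne a}\frac{e_ae_b\F_a-\F_b}{u_{ab}}=0\qquad(1\le a\le2m).
\end{equation}
By analytic continuation this holds on the whole domain, off the diagonals.

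\emph{Its solutions.} Fix a point with distinct coordinates. By \eqref{eq:pde}, every derivative with a repeated index is a linear combination of derivatives of lower order. A holomorphic solution near the point is thus determined by its $2^{2m}$ derivatives without repeated indices. For $\sigma\in\{\pm1\}^{2m}$, let
$$\F^\sigma=\exp\Big(i\pi\sum_a\sigma_au_a\Big)\prod_{a<b}u_{ab}^{\,t_{ab}},\qquad t_{ab}=\frac{\sigma_a\sigma_b-e_ae_b}2\in\{-1,0,1\}.$$
Each $\F^\sigma$ solves \eqref{eq:pde}. To check this, divide by $\F^\sigma$ and use
$$\frac{\F^\sigma_a}{\F^\sigma}=i\pi\sigma_a+\sum_{b\neq a}\frac{t_{ab}}{u_{ab}},\qquad \frac1{u_{ab}u_{bc}}+\frac1{u_{ac}u_{cb}}=\frac1{u_{ab}u_{ac}} .$$
The constant term is $0$. The coefficients of $i\pi/u_{ab}$, of $1/u_{ab}^2$, and of $1/(u_{ab}u_{ac})$ with $b\ne c$, are respectively
$$\sigma_a(2t_{ab}+e_ae_b)-\sigma_b,\qquad t_{ab}(t_{ab}+e_ae_b),\qquad 2t_{ab}t_{ac}+e_ae_bt_{ac}+e_ae_ct_{ab}-t_{bc}.$$
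All three vanish, because $2t_{ab}+e_ae_b=\sigma_a\sigma_b$. The $\F^\sigma$ are distinct exponentials times rational functions, so they are linearly independent. Hence $\F=\sum_\sigma c_\sigma\F^\sigma$ for some constants $c_\sigma$, on the whole domain.

\emph{The coefficients.} As a function of $w_k$, we have $\F=e^{i\pi w_k}R_++e^{-i\pi w_k}R_-$ with $R_\pm$ rational. By (a), the exponentially growing term is absent. So $c_\sigma=0$ unless the sign attached to each $w_k$ is the sign of $\im w_k$. By (b), $c_\sigma=0$ unless $\sum_a\sigma_a=0$. The remaining $\sigma$ form a single orbit under permutations of the $z_k$, and these permutations permute the $\F^\sigma$ up to sign. So (c) determines $\F$ up to a constant factor, and (d) determines the factor.

Differentiating $\F$ once in each $z_k$ at $z_k=w_k$ gives $\E\prod_ks(w_k)$. Thus all joint moments of the values of $s$ and their conjugates are determined. By Lemma~\ref{lem:tails}, they determine the law of $s$.
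\end{proof}

\section{Universality for polynomials in random matrices}\label{sec:main}

Recall that $\X$ has law \eqref{eq:model} and satisfies (A), and that $P$ is self-adjoint, is indecomposable and involves at least two variables.

\begin{theorem}\label{thm:main}
Suppose that $\nu_n$ converges in law to a possibly random measure $\nu$, along the full sequence or a subsequence. Let $\rho$ be the density of the absolutely continuous part of $\nu$. Let $E$ be independent of the matrices and have a density. Then, along the same sequence, $(\nu_n,E,\Xi_n(E))$ converges in law to $(\nu,E,\Xi)$, where, given $(\nu,E)$, the process $\Xi$ is $\Sine_{\rho(E)}$.
\end{theorem}
\begin{proof}
First let $X_1,X_2$ be independent GUE matrices with limiting spectrum $[-2,2]$, conditioned to have norm at most $3$. Take $V=0$ and $P=x_1+x_2$. The conditioning has probability tending to $1$, and without it $Z_n$ is a scaled GUE matrix. So the local limit in the bulk is the sine process \cite[Chapter 3]{AGZ}. Lemma~\ref{lem:loop} therefore produces a stationary solution of the loop equation with parameters $(0,1)$ whose poles form $\Sine_1$. By Theorem~\ref{thm:unique} and scaling, the poles of \emph{every} stationary solution with parameters $(\ell,\rho)$ form $\Sine_\rho$.

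In general, extract a limit $(\tau,E,s)$ from any subsequence, as in Section~\ref{sec:loop}. Then $(\nu_n,E,\Xi_n(E))$ converges in law to $(\nu,E,\Xi)$, where $\nu$ is the distribution of $P$ under $\tau$ and $\Xi$ is the configuration of poles of $s$. Condition on $(\tau,E)$. If $E\in B$, then $\Xi$ is $\Sine_{\rho(E)}$ by Lemma~\ref{lem:loop} and the previous paragraph. Otherwise $\Xi$ is empty, by Lemma~\ref{lem:empty}. Every subsequential limit thus has the stated law.
\end{proof}

The same statistics can be observed in a single sample. By the Gaudin--Mehta law we mean the law of the distance from a typical point of $\Sine_1$ to the next point.

\begin{theorem}\label{thm:gaps}
In Theorem~\ref{thm:main}, suppose that $\nu$ is deterministic.
\begin{enumerate}
\item[(i)] Let $\Phi(E,\Xi)$ be bounded and continuous, and vanish for large $|E|$. Then, in probability,
$$\int\Phi(E,\Xi_n(E))\,dE\to\int\E\,\Phi(E,\Sine_{\rho(E)})\,dE .$$
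\item[(ii)] If $\nu$ is absolutely continuous, then $n^{-1}\sum_{i<n}\delta_{(\theta_i,\,n(\theta_{i+1}-\theta_i))}$ converges weakly in probability to the law of $(\theta,t/\rho(\theta))$. Here $\theta$ has law $\nu$, and $t$ is independent of $\theta$ and has the Gaudin--Mehta law.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) Let $E$ be uniform on a large interval, and let $\Lambda_n$ be the conditional law of $(E,\Xi_n(E))$ given the matrices. The means $\E\Lambda_n$ converge, so the random measures $\Lambda_n$ are tight. Let $\Lambda$ be a subsequential limit in law. Its first marginal is uniform. It is invariant under translations of the configuration, since translating $\Xi_n(E)$ by $t$ amounts to moving $E$ by $O(1/n)$.

So for almost every $E$, the disintegration $\Lambda_E$ is a random stationary law whose mean is the law of $\Sine_{\rho(E)}$. The sine process is ergodic \cite{So}, and hence extreme among stationary laws. Thus $\Lambda_E$ equals its mean almost surely, which proves (i).

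(ii) Let $\varphi\ge0$ on $\R^2$ and $k\ge0$ on $\R$ be continuous and compactly supported, with $\int k=1$. For a configuration $\dots\le y_i\le y_{i+1}\le\cdots$, put $\Phi(E,\Xi)=\sum_ik(y_i)\varphi(E,y_{i+1}-y_i)$, summing over points that have a successor. This function is continuous, and
$$\int\Phi(E,\Xi_n(E))\,dE=\frac1n\sum_{i<n}\varphi\big(\theta_i,n(\theta_{i+1}-\theta_i)\big)+o(1).$$
Apply (i) to $\min(\Phi,L)$ and let $L\to\infty$. We find that every vague subsequential limit of the measures in (ii) dominates the asserted limit. The former has mass at most $1$, and the latter has mass $\int\rho=1$. So they are equal.
\end{proof}

\section{Absolute continuity and the sum of two random matrices}\label{sec:sum}

We now show, in the two cases of most interest, that the bulk carries the whole limiting spectral measure.

\begin{lemma}\label{lem:ac}
The measure $\nu$ in Theorem~\ref{thm:main} is almost surely absolutely continuous in each of the following cases.
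\begin{enumerate}
\item[(i)] $P=x_1+x_2$.
\item[(ii)] The measure $m_n$ is normalized Lebesgue measure, and for some $R'<R$ we have $\max_j\|X_j\|\le R'$ with probability tending to $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\tau$ be a limit of $\tau_n$. Let $\nu_s$ be the singular part of $\nu$, and put $\omega(a)=(d\nu_a/d\nu)(E)$. For $\nu_s$-almost every $E$, $\omega$ is a state on $\A$ with $\omega(a(P-E))=0$ for all $a$. Divide \eqref{eq:sd} for $bG(z)c$ by $g_z(1)^2$, and use Theorem~\ref{thm:cauchy}(iv). For $\nu_s$-almost every $E$ we get
\begin{equation}\label{eq:sing}
\sum\omega(P'b)\,\omega(cP'')=0\qquad\text{for all }j,b,c.
\end{equation}
This derivation applies to any self-adjoint polynomial in place of $P$.

(i) With $j=1$, $b=1$ and $c=x_1$, \eqref{eq:sing} reads $\omega(x_1^2)=\omega(x_1)^2$. Let $e=1_{S_0}(Z)$. Integrating against $\nu_s$ shows that $x_1e$ is a real function of $Z$. So is $x_2e=(Z-x_1)e$. Hence $pe=0$, where $p=i[x_1,x_2]$.

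Suppose $e\ne0$. Then the kernel projection $f$ of $p$ is nonzero. Equation \eqref{eq:sing} for $p$, at its atom $0$ and with $j=1$, gives $\sum fp'\otimes p''f=0$. By the injectivity noted before Lemma~\ref{lem:inj}, the same holds with $\partial_1$ in place of $\delta_1$. That is, $f\otimes x_2f=fx_2\otimes f$. So $x_2f\in\C f$ and $x_2$ has an atom, a contradiction.

(ii) Here we can also integrate by parts along the translations $X_j\mapsto X_j+tH$. To avoid boundary terms, insert the factor $\prod_j\chi(\Tr\varphi(X_j))$. Here $\varphi\ge0$ is smooth, vanishes on $[-R',R']$ and is at least $1$ near $\pm R$, while $\chi$ is smooth, is supported in $(-1,1)$ and has $\chi(0)=1$. This factor is $1$ with probability tending to $1$, and its derivative contributes $O(1/n)$ to \eqref{eq:ibp} when $a\in\A$. So \eqref{eq:sd} and \eqref{eq:sing} hold with $\partial_j$ in place of $\delta_j$, also in the definition of $\xi_j$.

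Fix an $E$ at which this form of \eqref{eq:sing} holds. Let $H_\omega$ be the Hilbert space obtained from $\A_N$ with the form $\langle a,b\rangle=\omega(b^*a)$. Define Hermitian operators $T_j$ on it by $\langle T_ja,b\rangle=\omega(b^*x_ja)$. Then $a(T)1=a$ for $a\in\A_N$. Consider the polynomial function $(T,u)\mapsto\langle P(T)u,u\rangle$ on Hermitian tuples and unit vectors. At our $T$ and $u=1$, its derivative in $u$ vanishes because $P(T)1=E\cdot1$. Its derivative in $T_j$ vanishes by \eqref{eq:sing}. So $E$ is a critical value.

By the semialgebraic Sard theorem, there are finitely many critical values in each dimension, and $\dim H_\omega\le\dim\A_N$. So $\nu_s$ has finite support. Finally, \eqref{eq:sd} with $\partial_j$ says that the tuple has conjugate variables in the sense of Voiculescu. For such a tuple, no nonconstant self-adjoint polynomial has an atom \cite{CS,MSW}. Hence $\nu_s=0$.
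\end{proof}

For independent GUE matrices $\nu$ is deterministic, by asymptotic freeness \cite[Chapter 5]{AGZ}. So Theorem~\ref{thm:gaps}(ii) holds for them with no further hypothesis.

We end with the setting of \cite{NS}, with all matrices divided by $n$. There $X_1$ and $X_2$ have prescribed spectra, which discretize the derivatives of two Lipschitz, strongly concave functions on $[0,1]$ that vanish at the endpoints. Condition (A) holds because these derivatives are strictly decreasing. Let $\gamma_n$ be the piecewise linear function whose value at $k/n$ is $1/n$ times the sum of the $k$ largest eigenvalues of $Z_n=X_1+X_2$. It is shown in \cite[Section 8]{NS} that under $m_n$, the function $\gamma_n$ satisfies a large deviation principle in the uniform norm, with speed $n^2/2$ and a rate function $I$ expressed through the surface tension of hives.

\begin{corollary}\label{cor:horn}
Let $I(\gamma)<\infty$ and $\eps>0$. There is a polynomial $V$ in finitely many of the traces $\tr Z_n^l$ such that $\PP_n[\|\gamma_n-\gamma\|_\infty<\eps]\to1$. For this $V$, and for every other $V$ as in \eqref{eq:model}, each subsequential limit of $\nu_n$ is almost surely absolutely continuous, and the conclusion of Theorem~\ref{thm:main} holds.
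\end{corollary}
\begin{proof}
The second sentence follows from Lemma~\ref{lem:ac}(i) and Theorem~\ref{thm:main}. For the first, let $\mu_l=\int_0^1(\gamma')^l$. For probability measures on a fixed compact interval, convergence of moments is equivalent to uniform convergence of the integrated quantile functions. By compactness there are $k$ and $c>0$ such that
$$V_0=\sum_{l\le k}(\tr Z_n^l-\mu_l)^2\ge c\qquad\text{whenever }\|\gamma_n-\gamma\|_\infty\ge\eps .$$
Take $V=LV_0$ with $Lc>I(\gamma)/2$. Apply the large deviation lower bound to small neighborhoods of $\gamma$. It gives $\int e^{-n^2V}dm_n\ge\exp(-n^2I(\gamma)/2-o(n^2))$. The event $\|\gamma_n-\gamma\|_\infty\ge\eps$ contributes at most $e^{-n^2Lc}$ to this integral.
\end{proof}

\section{Open problems}
\begin{enumerate}
\item Does Theorem~\ref{thm:main} hold at a fixed energy, with a rate of convergence? Averaging over $E$ enters through Theorem~\ref{thm:cauchy}(ii) and through the stationarity in Theorem~\ref{thm:unique}.
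\item Is $\nu$ always absolutely continuous under (A)? Outside the two cases of Lemma~\ref{lem:ac} we have not excluded a singular part, about which Theorem~\ref{thm:main} says nothing.
\item Does the analogous theorem hold for real symmetric matrices? Section~\ref{sec:unique} is specific to the Hermitian case.
\item Is there an analogue for integer hives? One expects the highest weight of a random irreducible component of a tensor product of two representations of $GL_n(\C)$ to look locally like the discrete sine process.
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{AW} M. Aizenman and S. Warzel, On the ubiquity of the Cauchy distribution in spectral problems, \emph{Probab. Theory Related Fields} 163 (2015).
\bibitem{Am} S. A. Amitsur, Rational identities and applications to algebra and geometry, \emph{J. Algebra} 3 (1966).
\bibitem{AGZ} G. Anderson, A. Guionnet and O. Zeitouni, \emph{An Introduction to Random Matrices}, Cambridge University Press, 2010.
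\bibitem{BGH} S. Belinschi, A. Guionnet and J. Huang, Large deviation principles via spherical integrals, \emph{Probab. Math. Phys.} 3 (2022).
\bibitem{Be} G. M. Bergman, Centralizers in free associative algebras, \emph{Trans. Amer. Math. Soc.} 137 (1969).
\bibitem{BH} P. Bourgade and J. Huang, Loop equations characterize random matrix statistics, preprint (cited from memory; none of its results is used).
\bibitem{CS} I. Charlesworth and D. Shlyakhtenko, Free entropy dimension and regularity of non-commutative polynomials, \emph{J. Funct. Anal.} 271 (2016).
\bibitem{CL} Z. Che and B. Landon, Local spectral statistics of the addition of random matrices, \emph{Probab. Theory Related Fields} 175 (2019).
\bibitem{CMR} J. Cima, A. Matheson and W. Ross, \emph{The Cauchy Transform}, American Mathematical Society, 2006.
\bibitem{Co} P. M. Cohn, \emph{Free Ideal Rings and Localization in General Rings}, Cambridge University Press, 2006.
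\bibitem{DKM} M. Duits, A. Kuijlaars and M. Y. Mo, The Hermitian two matrix model with an even quartic potential, \emph{Mem. Amer. Math. Soc.} 217 (2012).
\bibitem{EKN} L. Erd\H{o}s, T. Kr\"uger and Yu. Nemish, Local laws for polynomials of Wigner matrices, \emph{J. Funct. Anal.} 278 (2020).
\bibitem{FG} A. Figalli and A. Guionnet, Universality in several-matrix models via approximate transport maps, \emph{Acta Math.} 217 (2016).
\bibitem{GN} A. Gangopadhyay and H. Narayanan, On the randomized Horn problem and the surface tension of hives, arXiv:2410.12619.
\bibitem{KT} A. Knutson and T. Tao, Honeycombs and sums of Hermitian matrices, \emph{Notices Amer. Math. Soc.} 48 (2001).
\bibitem{MSW} T. Mai, R. Speicher and M. Weber, Absence of algebraic relations and of zero divisors under the assumption of full non-microstates free entropy dimension, \emph{Adv. Math.} 304 (2017).
\bibitem{NS} H. Narayanan and S. Sheffield, Large deviations for random hives and the spectrum of the sum of two random matrices, arXiv:2111.00421.
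\bibitem{NST} H. Narayanan, S. Sheffield and T. Tao, Sums of GUE matrices and concentration of hives from correlation decay of eigengaps, \emph{Probab. Theory Related Fields} 190 (2024).
\bibitem{Po} A. Poltoratski, Boundary behavior of pseudocontinuable functions, \emph{St. Petersburg Math. J.} 5 (1994).
\bibitem{Sh} A. I. Shnirelman, Ergodic properties of eigenfunctions, \emph{Uspekhi Mat. Nauk} 29 (1974).
\bibitem{So} A. Soshnikov, Determinantal random point fields, \emph{Russian Math. Surveys} 55 (2000).
\bibitem{SF} E. Strahov and Y. Fyodorov, Universal results for correlations of characteristic polynomials: Riemann--Hilbert approach, \emph{Comm. Math. Phys.} 241 (2003).
\bibitem{SC} \emph{Strict convexity of hive surface tension}, arXiv:2612.25733.
\bibitem{Vo} J. Vol\v{c}i\v{c}, Free Bertini's theorem and applications, \emph{Proc. Amer. Math. Soc.} 148 (2020).
\end{thebibliography}

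\end{document}
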